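\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\Ha}{\mathcal{H}}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Degenerate points in the fully nonlinear Signorini problem]{Degenerate free boundary points in the\\ fully nonlinear Signorini problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the degenerate part of the free boundary in the thin obstacle problem for convex fully nonlinear operators.

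For every such operator, solutions have a second order expansion at all degenerate points, with a universal logarithmic error, and singular points lie on $C^1$ manifolds. For almost every solution in a monotone family the degenerate set has zero $\Ha^{n-3}$ measure, so that in $\R^3$ the free boundary is generically regular.

When the operator and the obstacle are smooth, the free boundary is countably $(n-2)$-rectifiable outside the points of infinite order. Even solutions with zero obstacle have no such points.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the free boundary in the fully nonlinear thin obstacle problem, at the points that the existing theory leaves aside. Throughout, $n\geq3$ and $u\in C(B_1)$ is a bounded viscosity solution to
\begin{equation}
\label{eq.main}
\left\{\begin{array}{rcll}
F(D^2u)&=&0&\textrm{ in }B_1\setminus\{x_n=0,\ u=\varphi\}\\
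F(D^2u)&\leq&0&\textrm{ in }B_1\\
u&\geq&\varphi&\textrm{ on }B_1\cap\{x_n=0\}.
\end{array}\right.
\end{equation}
The obstacle $\varphi$ is regarded as a function on $B_1\subset\R^n$ independent of $x_n$, and
\begin{equation}
\label{eq.F}
F\textrm{ is convex, uniformly elliptic with constants }\lambda\leq\Lambda,\textrm{ and }F(0)=0.
\end{equation}
The free boundary $\Gamma(u)$ is the boundary of the contact set $\Con(u)=\{x_n=0,\ u=\varphi\}$, relative to $B_1\cap\{x_n=0\}$.

For the Laplacian there is a detailed theory. Solutions are $C^{1,1/2}$ on each side \cite{Caf79,AC04}, and the free boundary is a $C^{1,\alpha}$ manifold near regular points \cite{ACS08}. At singular points blow-ups are unique, with a logarithmic rate of convergence, and these points lie on $C^1$ manifolds \cite{GP09,CSV20}. For the zero obstacle, the whole free boundary is $(n-2)$-rectifiable \cite{FS18}, and solutions have an expansion outside a set of dimension $n-3$ \cite{FSe24}. Generically the non-regular set has dimension at most $n-3$ \cite{FR21}, and it is empty in $\R^3$ and $\R^4$ \cite{FT23}, which is the thin version of Schaeffer's conjecture \cite{Sch74}. These results on the free boundary rest on monotonicity formulas.

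For nonlinear $F$, the $C^{1,\alpha}$ estimate is due to Milakis and Silvestre \cite{MS08} for even solutions, and to Fern\'andez-Real \cite{Fer16} in general. Call $z\in\Gamma(u)$ \emph{degenerate}, and write $z\in\Deg(u)$, if
\begin{equation}
\label{eq.deg}
u-\varphi=O(|x-z|^{2-\eps})\ \textrm{ on }\{x_n=0\},\quad\textrm{for every }\eps>0.
\end{equation}
The other free boundary points are \emph{regular}. Ros-Oton and Serra \cite{RS17} proved that regular points form an open subset of $\Gamma(u)$, which is a $C^1$ manifold of dimension $n-2$. Colombo, Fern\'andez-Real, and Ros-Oton \cite{CFR24} proved uniqueness of blow-ups at regular points and found the optimal regularity of solutions.

To our knowledge, almost quadratic growth is all that was known at degenerate points. There was no quadratic bound, and no restriction on the size of $\Deg(u)$. Assuming $F$ to be smooth does not reduce the matter to the linear theory. Indeed, $D^2u$ is unbounded near regular points, and these may accumulate at a degenerate point, so the coefficients $F_{ij}(D^2u)$ cannot be treated as continuous there.

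Our first result holds for all operators of the form \eqref{eq.F}, including the Bellman operators and the maximal Pucci operator.

\begin{thm}
\label{thm.1}
Let $F$ satisfy \eqref{eq.F}, let $u$ solve \eqref{eq.main} with $\varphi\in C^4$, and set $K_0=\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^4(B_1)}$. For every $z\in\Deg(u)\cap B_{1/2}$ there is a polynomial $P_z$ of degree at most two, with $F(D^2P_z)=0$, such that
\begin{equation}
\label{eq.exp}
\|u-P_z\|_{L^\infty(B_r(z))}\leq CK_0\,r^2|\log r|^{-\gamma}\quad\textrm{for }0<r<\tfrac14.
\end{equation}
The matrix $H_z=D^2_{x'}(P_z-\varphi)(z)$ is nonnegative, and the following alternative holds.
\begin{enumerate}[(a)]
\item (Singular points) If $H_z\neq0$, then near $z$ the set $\Deg(u)$ is contained in a $C^1$ manifold of dimension $\dim\ker H_z\leq n-2$.
\item (Flat points) If $H_z=0$, then the right-hand side of \eqref{eq.exp} can be replaced by $CK_0r^{2+\gamma}$.
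\end{enumerate}
The constants $C$ and $\gamma\in(0,1)$ depend only on $n$, $\lambda$, and $\Lambda$.
\end{thm}

We denote the set of singular points by $\Sing(u)$. The second result, in the same generality, gives Schaeffer's conjecture for \eqref{eq.main} in the physical dimension.

\begin{thm}
\label{thm.2}
Let $F$ satisfy \eqref{eq.F} and let $\varphi\in C^4$. Let $(u_t)_{t\in[0,1]}$ be solutions to \eqref{eq.main}, nondecreasing in $t$, such that for some $c>0$
\begin{equation}
\label{eq.family}
(u_s-u_t)(\pm\tfrac12e_n)\geq c(s-t)\quad\textrm{for }s>t.
\end{equation}
Then, for almost every $t$,
\[
\Ha^{n-3}(\Deg(u_t))=0,\qquad\textrm{and}\qquad\Ha^{n-4}(\Sing(u_t))=0\ \textrm{ if }n\geq4.
\]
In particular, if $n=3$, then for almost every $t$ all free boundary points of $u_t$ are regular.
\end{thm}

For instance, the solutions with boundary data $g+t$ form such a family.

It remains to understand the flat points of an individual solution. For this we assume that $F$ and $\varphi$ are smooth. The \emph{order} of a flat point $z$ is
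\[
\kappa(z)=\sup\{k:\ u-\varphi-x_nQ=O(|x-z|^k)\textrm{ for some polynomial }Q\}.
\]
By Theorem~\ref{thm.1}(b), $\kappa(z)\geq2+\gamma$. The term $x_nQ$ plays the role of the odd part of $u$, which for the Laplacian can simply be removed. By a \emph{model solution} we mean a solution to \eqref{eq.main} for the Laplacian and the zero obstacle that is even in $x_n$.

\begin{thm}
\label{thm.3}
Let $F\in C^\infty$ satisfy \eqref{eq.F}, let $u$ solve \eqref{eq.main} with $\varphi\in C^\infty$, and let $E$ be the set of flat points of finite order.
\begin{enumerate}[(a)]
\item For each $z\in E$ there is a nonzero $\kappa(z)$-homogeneous model solution in $\R^n$. In particular, $\kappa(z)\geq3$.
\item For all $z\in E$ outside a set of Hausdorff dimension at most $n-3$,
\[
(u-\varphi-x_nQ)(z+Ax)=p(x)+O(|x|^{\kappa(z)+\alpha}).
\]
Here $Q$ is a polynomial, $A$ is a linear isomorphism preserving $\{x_n=0\}$, $p$ is a nonzero $\kappa(z)$-homogeneous model solution of two variables, and $\alpha>0$, all depending on $z$.
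\item The set $E$ is countably $(n-2)$-rectifiable.
\end{enumerate}
\end{thm}

Points of infinite order must be excluded in general: $u\equiv0$ solves \eqref{eq.main} for every $\varphi\leq0$, so the contact set can be any closed set. In the following two situations we can describe the entire free boundary. The first is the symmetric setting of \cite{MS08} with zero obstacle. The second is modelled on \cite{BFR18}.

\begin{cor}
\label{cor.1}
Let $F$ satisfy \eqref{eq.F} and let $u$ solve \eqref{eq.main}. Assume one of the following:
\begin{enumerate}[(a)]
\item $F\in C^\infty$, $\varphi=0$, and $u$ is even in $x_n$;
\item $\varphi\in C^4$, $F(D^2\varphi)<0$, and $u(x',x_n)\leq u(x',0)$.
\end{enumerate}
Then $\Gamma(u)$ is countably $(n-2)$-rectifiable, and hence has Hausdorff dimension at most $n-2$. In case (a) all flat points have finite order, and in case (b) there are no flat points.
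\end{cor}

We do not estimate the size of the flat set of an individual solution when $F$ is merely Lipschitz, nor do we prove that $\Ha^{n-2}(\Gamma(u))$ is locally finite.

Theorems~\ref{thm.1} and~\ref{thm.2} use no monotonicity formula. Both come from Proposition~\ref{prop.sep}: a solution lying above $u+t|x_n|$ cannot touch the obstacle within distance $c\sqrt{t/m}$ of a degenerate point of $u$, where $m$ is the semiconvexity constant of $u-\varphi$. At each scale, this bounds the distance from $u$ to a solution without obstacle by the defect of convexity of $u$. In turn, that distance, measured in a weak norm, forces the defect to decrease at the next scale. Hence these distances are summable. The improvement of convexity adapts an argument of Savin and Yu \cite{SY23} for the thick obstacle problem, which goes back to Caffarelli \cite{Caf77}. The passage from a separation estimate to generic regularity follows \cite{Mon03,FRS20,FR21}.

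For Theorem~\ref{thm.3}, the gain $r^\gamma$ at flat points allows us to approximate $u$ by model solutions with a power error, and so to borrow their frequency function. We then use a dichotomy between scales, an idea taken from \cite{FRS24,FSe24}.

We write $x=(x',x_n)$, $B_r^*=B_r\cap\{x_n=0\}$, and $B_r^\pm=B_r\cap\{\pm x_n>0\}$. The hyperplane $\{x_n=0\}$ is the \emph{thin space}, and $\tau$ always denotes a unit vector in it. The Pucci operators $\M^\pm$ are normalised so that $\M^-(N)\leq F(M+N)-F(M)\leq\M^+(N)$. A constant is \emph{universal} if it depends only on $n$, $\lambda$, and $\Lambda$. A set is countably $(n-2)$-rectifiable if, up to an $\Ha^{n-2}$-null set, it lies in countably many Lipschitz graphs of dimension $n-2$.

Section~\ref{sec.2} contains the separation estimate and the proof of Theorem~\ref{thm.1}. Theorem~\ref{thm.2} is proved in Section~\ref{sec.3}, and Theorem~\ref{thm.3} and Corollary~\ref{cor.1} in Section~\ref{sec.4}.

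\section{Separation estimate and second order expansion}
\label{sec.2}

\subsection{Preliminaries}
We start from the following result.

\begin{thm}[{\cite[Theorem 1.1, Propositions 2.1 and 2.2]{Fer16}}]
\label{thm.known}
Let $u$ solve \eqref{eq.main} with $F$ as in \eqref{eq.F} and $\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^{1,1}(B_1)}\leq1$. Then, for universal $\alpha>0$ and $C$,
\[
\|u\|_{C^{1,\alpha}(\overline{B^\pm_{1/2}})}\leq C\qquad\textrm{and}\qquad u_{\tau\tau}\geq-C\ \textrm{ in }B_{1/2}.
\]
\end{thm}

In particular, the tangential derivatives of $u-\varphi$ are continuous in $B_1$ and vanish on $\Con(u)$.

The class of problems \eqref{eq.main}--\eqref{eq.F} is preserved by dilations and by multiplication of $u$ by positive constants. It is also preserved by subtracting a quadratic polynomial $P$ with $F(D^2P)=0$, which replaces $F$ by $F(\,\cdot+D^2P)$.

From \cite{CC95} we use the maximum principle, the weak Harnack inequality (with exponent $p_0$), the local maximum principle, the Harnack inequality, and the Evans--Krylov estimate. We use Hopf's lemma in the following form: if $W\geq0$ and $\M^-(D^2W)\leq0$ in $B_1^+$, and $W\geq1$ on a ball of radius $\sigma$, then $W\geq c_\sigma x_n$ in $B^+_{1/2}$.

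Since $F$ is convex, convex combinations of supersolutions are supersolutions \cite[Section 5.4]{CC95}. Hence, if $F(D^2v_i)\leq0$ and $\theta_i\geq0$, then
\begin{equation}
\label{eq.cone}
\M^-\Big(D^2\sum_i\theta_i(v_i-u)\Big)\leq0\quad\textrm{outside }\Con(u).
\end{equation}
We may add to the sum any tangential derivative $\xi\cdot\nabla u$, because it is the locally uniform limit of $(u(\cdot+s\xi)-u)/s$ as $s\downarrow0$.

The next barrier argument is the one in \cite{ACS08}.

\begin{lem}
\label{lem.barrier}
There is a universal $\delta>0$ with the following property. Let $\Con$ be a closed subset of the thin space, and let $W\in C(B_{1/2})$ satisfy
\[
\M^-(D^2W)\leq\delta\ \textrm{ in }B_{1/2}\setminus\Con,\qquad W\geq0\ \textrm{ on }\Con,\qquad W\geq|x_n|-\delta\ \textrm{ in }B_{1/2}.
\]
Then $W\geq0$ in $B_{1/4}$.
\end{lem}

\begin{proof}
Suppose that $W(z)<0$ with $z\in B_{1/4}$. Let $q=\eta|x'-z'|^2-x_n^2$, with $\eta>0$ universal and such that $\M^+(D^2q)\leq-\lambda$. On the boundary of the cylinder $\{|x'-z'|<\frac18,\ |x_n|<\frac14\}$ we have
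\[
W+q\geq\eta|x'-z'|^2+\tfrac34|x_n|-\delta>0
\]
if $\delta$ is small. Thus $W+q$ has a negative interior minimum, which is not attained on $\Con$. At that point $\lambda\leq\M^-(-D^2q)\leq\delta$, which is false for $\delta$ small.
\end{proof}

\subsection{Separation estimate}

\begin{prop}
\label{prop.sep}
Let $u$ and $v$ solve \eqref{eq.main} with the same $F$ and the same $\varphi\in C^4$, and let $0\in\Deg(u)$. Assume that, for some $m\geq0$ and $t>0$,
\[
(u-\varphi)_{\tau\tau}\geq-m\ \textrm{ for all }\tau,\qquad|D^4\varphi|\leq m,\qquad v\geq u+t|x_n|\qquad\textrm{in }B_1.
\]
Then every $y_0\in\Con(v)\cap B_{1/4}$ satisfies $t\leq C_0m|y_0|^2$, with $C_0$ universal.
\end{prop}

\begin{proof}
Suppose that $t>C_0m|y_0|^2$. We will contradict \eqref{eq.deg}. Write $\bar u=u-\varphi$ and $\bar v=v-\varphi$.

\smallskip\noindent{\bf Step 1:} For $y\in B^*_{1/2}$ and $\xi$ in the thin space, define in $B_{1/2}$
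\[
W_{y,\xi}(x)=\bar v(x+y)-\bar u(x)-(y+\xi)\cdot\nabla\bar u(x).
\]
On $\Con(u)$ this equals $\bar v(x+y)\geq0$. By semiconvexity,
\[
W_{y,\xi}\geq t|x_n|-\tfrac m2|y|^2-C'|\xi|,
\]
where $C'$ may depend on $u$ and $\varphi$. By \eqref{eq.cone} and Taylor's formula for $D^2\varphi$,
\begin{equation}
\label{eq.Weq}
\M^-(D^2W_{y,\xi})\leq Cm|y|^2+C'|\xi|\quad\textrm{outside }\Con(u).
\end{equation}
If $C_0$ is large, Lemma~\ref{lem.barrier} applied to $W_{y,\xi}/t$ gives $\sigma\in(0,\frac18)$ such that
\begin{equation}
\label{eq.Wpos}
W_{y,\xi}\geq0\ \textrm{ in }B_{1/4}\qquad\textrm{whenever }|y-y_0|<2\sigma,\ |\xi|<2\sigma.
\end{equation}
Given $x\in B^*_\sigma$ and $\zeta\in B^*_\sigma(y_0)$, take $y=y_0-x$ and $\xi=\zeta-y$. Since $\bar v(y_0)=0$, we obtain
\[
\zeta\cdot\nabla\bar u(x)\leq-\bar u(x)\leq0.
\]
It follows that
\begin{equation}
\label{eq.poscone}
\bar u(-s\zeta)>0\quad\textrm{for }0<s<\sigma,\ \zeta\in B^*_\sigma(y_0).
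\end{equation}
Otherwise $\bar u$ would vanish on $-s\zeta+sB^*_\sigma(y_0)$, which is a thin neighbourhood of the free boundary point $0$. In particular $y_0\neq0$.

\smallskip\noindent{\bf Step 2:} Let $W=W_{y_0,0}$ and $b(r)=\inf_{B_r\setminus B_r^*}W/|x_n|$. We have $W\geq0$ in $B_{1/4}$, and $W\geq t/16$ where $|x_n|\geq\frac18$. The right-hand side of \eqref{eq.Weq} is at most $Ct/C_0$. Hopf's lemma, being proved with a strict barrier, remains true with a small right-hand side. So $b(\frac18)>0$ if $C_0$ is large.

For small $r$ let $\widetilde W(x)=W(rx)/(rb(r))$. Then $\widetilde W\geq|x_n|$ in $B_1$, and $\M^-(D^2\widetilde W)\leq C'r$ outside the rescaled contact set. By \eqref{eq.poscone}, this set misses a ball around $x^*=-y_0/(2|y_0|)$ whose radius is independent of $r$. The weak Harnack inequality gives $\widetilde W\geq c$ in a smaller ball, and therefore $\widetilde W-|x_n|\geq c/2$ in a fixed neighbourhood of $x^*$. By Hopf's lemma in each half ball, $\widetilde W-|x_n|\geq c'|x_n|$ in $B_{1/2}$. Here $c,c'>0$ are independent of $r$. Thus, for all small $r$,
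\[
b(r/2)\geq(1+c')b(r)\qquad\textrm{and}\qquad W(rx^*)\geq crb(r).
\]
Hence $W(-sy_0)\geq cs^{1-\eps}$ for some $\eps\in(0,1)$ and all small $s$. Since $\bar v$ is Lipschitz and vanishes at $y_0$,
\[
\frac{d}{ds}\bar u(-sy_0)=W(-sy_0)-\bar v(y_0-sy_0)+\bar u(-sy_0)\geq cs^{1-\eps}-C's.
\]
So $\bar u(-sy_0)\geq cs^{2-\eps}$ for small $s$, against \eqref{eq.deg}.
\end{proof}

\subsection{Improvement of convexity}
To prove Theorem~\ref{thm.1} we move $z$ to the origin. We subtract the second order Taylor polynomial of $\varphi$, corrected by the multiple of $x_n^2$ that makes it solve the equation. After rescaling, we may assume that
\begin{equation}
\label{eq.norm}
0\in\Deg(u),\qquad\|u\|_{L^\infty(B_1)}+\|\varphi\|_{C^4(B_1)}\leq1,\qquad\varphi=O(|x|^3).
\end{equation}
Then $r^{-2}\varphi(r\,\cdot)$ has $C^4$ norm at most $Cr$. Define
\[
m(r)=r+\sup_\tau\,\sup_{B_r}\,(u_{\tau\tau})^-,\qquad d(r)=m(8r)-m(r/2)\geq7r.
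\]
By Theorem~\ref{thm.known}, $m(\frac12)\leq C$. Let $h_r$ solve $F(D^2h_r)=0$ in $B_r$ with $h_r=u$ on $\de B_r$. By comparison, $h_r\leq h_{r'}\leq u$ in $B_{r'}$ for $r'<r$.

\begin{lem}
\label{lem.conv}
Assume \eqref{eq.norm} and let $r\leq\frac1{16}$. Then, with $C$ universal:
\begin{enumerate}[(a)]
\item $u-h_r\leq Cr^2m(8r)$ in $B_r$.
\item $\big(\fint_{B_{r/2}}(u-h_r)^{p_0}\big)^{1/p_0}\leq Cr^2d(r)$.
\item If $\eps\geq0$ and $u_{\tau\tau}\geq-\eps$ in $B_{r/20}(\frac r8e_n)$ for all $\tau$, then $m(8r)\leq C(d(r)+\eps)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $v$ solve the thin obstacle problem in $B_{8r}$ with boundary data $u+tr^2$. By comparison $u\leq v\leq u+tr^2$, and by Hopf's lemma $v-u\geq ctr|x_n|$ in $B_{4r}$. Take $t=Cm(8r)$ with $C$ large. Proposition~\ref{prop.sep}, rescaled to $B_{4r}$, shows that $v$ has no contact point in $B_r$. So $F(D^2v)=0$ in $B_r$, and comparison gives $h_r\geq v-tr^2\geq u-tr^2$.

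(b) For small $y\neq0$ in the thin space, let
\[
U_y(x)=\frac{u(x+y)+u(x-y)-2u(x)}{|y|^2}+m(8r)+C_1r.
\]
Then $U_y\geq0$ in $\overline{B_r}$. On $\Con(u)$ the second difference of $u$ is at least that of $\varphi$, so $U_y\geq m(8r)$ there for a universal $C_1$. We observe that
\begin{equation}
\label{eq.gain}
\begin{gathered}
\textrm{if }\eta\leq m(8r)\textrm{ and }U_y\geq\eta\textrm{ in }B_{r/2}\textrm{ for all small }y,\\
\textrm{then }\eta\leq Cd(r).
\end{gathered}
\end{equation}
Indeed, letting $y\to0$ gives $m(r/2)\leq r/2+m(8r)+C_1r-\eta$, and $d(r)\geq7r$.

By (a) there is a universal $c>0$ with $cr^{-2}(u-h_r)\leq m(8r)$. The function $U_y+cr^{-2}(h_r-u)$ is nonnegative on $\de B_r$ and on $\Con(u)$. By \eqref{eq.cone} it is a supersolution for $\M^-$ elsewhere, so it is nonnegative in $B_r$. Now \eqref{eq.gain} gives $\inf_{B_{r/2}}(u-h_r)\leq Cr^2d(r)$. Since $u-h_r$ is a nonnegative supersolution in the whole of $B_r$, the weak Harnack inequality yields (b).

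(c) The function $\min\{U_y,m(8r)\}$ attains its maximum at every point of $\Con(u)$. It is therefore a nonnegative supersolution in the whole of $B_r$. For small $y$ it is at least $m(8r)-\eps$ in $B_{r/40}(\frac r8e_n)$. By the weak Harnack inequality, $U_y\geq c(m(8r)-\eps)$ in $B_{r/2}$, and we use \eqref{eq.gain} again.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.1}}

\begin{proof}[Proof of Theorem~\ref{thm.1}]
We assume \eqref{eq.norm}. We first find the polynomial, then the rate of convergence, and finally the manifold.

\smallskip\noindent{\bf Step 1:} Let $\rho\leq\frac1{16}$ be a small universal constant. For $j\geq1$ put
\[
r_j=\rho^j,\qquad h_j=h_{r_j},\qquad m_j=m(8r_j),\qquad d_j=m_j-m_{j+1}\geq d(r_j).
\]
Among the quadratic polynomials with $F(D^2P_j)=0$, let $P_j$ minimise
\[
b_j=r_j^{-2}\|h_j-P_j\|_{L^\infty(B_{r_j/2})}.
\]
We have $0\leq h_{j+1}-h_j\leq u-h_j$ in $B_{r_{j+1}}$. The Harnack inequality and Lemma~\ref{lem.conv}(b) give
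\[
h_{j+1}-h_j\leq C_\rho r_j^2d_j\quad\textrm{in }B_{r_{j+1}/2}.
\]
By the Evans--Krylov estimate for $h_j-P_j$, the second order Taylor polynomial of $h_j$ at $0$ approximates $h_j$ within $C\rho^{2+\alpha}r_j^2b_j$ in $B_{r_{j+1}}$. We fix $\rho$ so that $C\rho^\alpha\leq\frac12$. Then
\[
b_{j+1}\leq\tfrac12b_j+Cd_j,\qquad\|P_{j+1}-P_j\|_{L^\infty(B_r)}\leq Cr^2(b_j+d_j)\quad\textrm{for }r\geq r_j.
\]
Let $e_j=m_j+\eta b_j$, with $\eta>0$ small and universal. Then $e_1\leq C$, and
\begin{equation}
\label{eq.delta}
\delta_j:=e_j-e_{j+1}\geq c(b_j+d_j)\geq cr_j.
\end{equation}
Summing in $j$, we see that $P_j$ converges to a polynomial $P$ with $F(D^2P)=0$ and universally bounded coefficients. Using also Lemma~\ref{lem.conv}(a),
\begin{equation}
\label{eq.uP}
\|P-P_j\|_{L^\infty(B_{r_j})}+\|u-P\|_{L^\infty(B_{r_j/2})}\leq Cr_j^2e_j.
\end{equation}
In particular $u-P=O(|x|^2)$, so $P(x',0)$ is a quadratic form. Let $a=|D^2_{x'}P|\leq C$.

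\smallskip\noindent{\bf Step 2:} We claim that
\begin{equation}
\label{eq.ode}
e_j-e_{j+1}\geq c\,e_j\Big(\frac{e_j}{a+e_j}\Big)^{n/p_0}.
\end{equation}
Choose $\sigma$ so that $P^0=P-P(x',0)+\sigma x_n^2$ satisfies $F(D^2P^0)=0$. By ellipticity $|\sigma|\leq Ca$. Since $P^0$ vanishes on the thin space, $u-P^0$ solves a problem of the form \eqref{eq.main} with the same obstacle. It is bounded by $Cr_j^2(a+e_j)$ in $B_{r_j/2}$. Thus Theorem~\ref{thm.known} and \eqref{eq.uP} give
\[
|u-P_j|+r_j|\nabla(u-P_j)|\leq Cr_j^2(a+e_j)\quad\textrm{in }B_{r_j/4}.
\]
On the other hand, the $L^{p_0}$ average of $u-P_j$ on $B_{r_j/2}$ is at most $Cr_j^2\delta_j$, by Lemma~\ref{lem.conv}(b) and \eqref{eq.delta}. Interpolating,
\[
\|u-P_j\|_{L^\infty(B_{r_j/4})}\leq Cr_j^2\eps_j,\qquad\eps_j:=\delta_j^{\frac{p_0}{n+p_0}}(a+e_j)^{\frac{n}{n+p_0}}\geq\delta_j.
\]
Now $u(0)=0$, and $u\geq-Cr_j^3$ on $B^*_{r_j}$. Hence $P_j(x)+P_j(-x)-2P_j(0)\geq-Cr_j^2\eps_j$ on $B^*_{r_j/4}$, that is, $D^2_{x'}P_j\geq-C\eps_j$. The Evans--Krylov estimate for $u-P_j$ in $B_{r_j/10}(\frac{r_j}8e_n)$ then gives $u_{\tau\tau}\geq-C\eps_j$ in $B_{r_j/20}(\frac{r_j}8e_n)$. By Lemma~\ref{lem.conv}(c), $m_j\leq C\eps_j$. As $b_j\leq C\delta_j$, we get $e_j\leq C\eps_j$, which is \eqref{eq.ode}.

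Since $a+e_j\leq C$, inequality \eqref{eq.ode} implies $e_j\leq Cj^{-p_0/n}$. If $a=0$, it implies $e_j\leq C(1-c)^j$. Together with \eqref{eq.uP}, this proves \eqref{eq.exp} and (b). The inequality $H_z\geq0$ follows from $u\geq\varphi$.

\smallskip\noindent{\bf Step 3:} We return to the original solution. If $z$ and $z'$ are degenerate points at small distance $r$, then \eqref{eq.exp} gives
\begin{equation}
\label{eq.whitney}
\|P_z-P_{z'}\|_{L^\infty(B_r(z'))}\leq CK_0r^2|\log r|^{-\gamma}.
\end{equation}
By Whitney's extension theorem, there is locally a $C^2$ function $f$ on the thin space with $\nabla f(z)=0$ and $D^2f(z)=H_z$ at every degenerate point $z$. Part (a) follows from the implicit function theorem, applied to the components of $\nabla f$ along the range of $H_z$.
\end{proof}

\section{Generic regularity}
\label{sec.3}

We need a borderline form of Sard's lemma, in the spirit of \cite{Bat93}.

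\begin{lem}
\label{lem.sard}
Let $d\geq2$, let $Z\subset\R^d$ be bounded, and let $T:Z\to\R$ satisfy $|T(x)-T(y)|\leq C|x-y|^2$. Then $\Ha^{d-2}(T^{-1}(t))=0$ for almost every $t$.
\end{lem}

\begin{proof}
We may assume that $Z$ is compact. Let $x$ be a density point of $Z$, and fix an integer $k$. Any $y\in Z$ close enough to $x$ is joined to $x$ by a chain in $Z$ with $k$ steps of length at most $3|x-y|/k$. Hence $|T(y)-T(x)|\leq9C|x-y|^2/k$, and so $T(y)-T(x)=o(|x-y|^2)$.

Let $\eps>0$. By Vitali's lemma we can cover the density points by balls with $\sum r_i^d\leq C$, on each of which $T$ oscillates by at most $\eps r_i^2$. We cover the remaining null set by balls with $\sum r_i^d\leq\eps$. Let $I_i$ be the smallest interval containing the values of $T$ on the $i$-th ball. Up to a constant, the function $\sum r_i^{d-2}\chi_{I_i}(t)$ bounds the $(d-2)$-dimensional Hausdorff content of $T^{-1}(t)$. Its integral is at most $C\eps$, and $\eps$ is arbitrary.
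\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.2}]
We work in a ball $B_R$ with $R<1$, and constants may depend on $R$ and on the family. Since $u_0\leq u_t\leq u_1$, the estimates of Theorems~\ref{thm.known} and~\ref{thm.1} are uniform in $t$. By \eqref{eq.family}, the Harnack inequality, and Hopf's lemma,
\[
u_s-u_t\geq c(s-t)|x_n|\quad\textrm{in }B_{(1+R)/2},\quad\textrm{for }s>t.
\]
Let $z\in\Deg(u_t)\cap B_R$ and $z'\in\Deg(u_s)\cap B_R$, with $s\geq t$. Proposition~\ref{prop.sep}, applied in a ball around $z$, gives
\[
s-t\leq C|z-z'|^2
\]
if $|z-z'|$ is small, and otherwise this bound is trivial. So the parameter $t$ defines a function on $Z=\bigcup_t\Deg(u_t)\cap B_R\subset\R^{n-1}$ that satisfies the hypothesis of Lemma~\ref{lem.sard}. The first assertion follows.

For the second, we check that \eqref{eq.whitney} still holds for such $z$ and $z'$. Let $r=|z-z'|$ be small and let $\omega=r^2|\log r|^{-\gamma}$. Since $u_s\geq u_t$, we have $P_{z'}-P_z\geq-C\omega$ in $B_{2r}(z')$. Since $P_{z'}(z')=\varphi(z')\leq u_t(z')$, we have $(P_{z'}-P_z)(z')\leq C\omega$. Both polynomials solve the equation, so the Harnack inequality gives \eqref{eq.whitney}. As in Step 3 above, $\bigcup_t\Sing(u_t)$ is then contained in countably many $C^1$ graphs of dimension $n-2$. We apply Lemma~\ref{lem.sard} on each of them, with $d=n-2$.
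\end{proof}

\section{Flat points}
\label{sec.4}

In this section $F$ and $\varphi$ are smooth, except in the proof of Corollary~\ref{cor.1}(b). The symbols $r_j$, $h_j$, and $e_j$ are given new meanings.

\subsection{Model solutions}
We recall some standard facts; see \cite{ACS08,PSU12,FSe24}. A solution for the Laplacian and the zero obstacle is the sum of a model solution and an odd harmonic function. For any function $h$ write $a_h(r)=(\fint_{\de B_r}h^2)^{1/2}$. If $h\not\equiv0$ is a model solution, its frequency
\[
N_h(r)=\frac{r\int_{B_r}|\nabla h|^2}{\int_{\de B_r}h^2}=\frac{r\,a_h'(r)}{a_h(r)}
\]
is nondecreasing, so $\log a_h$ is a convex nondecreasing function of $\log r$. For any $\kappa$, the function $Z=x\cdot\nabla h-\kappa h$ satisfies
\begin{equation}
\label{eq.almgren}
a_Z(r)^2=a_h(r)^2\Big(\frac r2N_h'(r)+(N_h(r)-\kappa)^2\Big).
\end{equation}
The functions $|h|$ and $|Z|$ are subharmonic, and so is $|h-p|$ for any other model solution $p$. The positive homogeneities of model solutions of two variables are
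\[
\mathcal A=\{1,2,3,\dots\}\cup\{\tfrac32,\tfrac72,\tfrac{11}2,\dots\}.
\]

If $p$ is a $\kappa$-homogeneous model solution and $f=h-p$, then $f\Delta f\geq-h\Delta p\geq0$. Integrating by parts,
\begin{equation}
\label{eq.weiss}
\begin{split}
(N_h(1)-\kappa)\int_{\de B_1}h^2&=\int_{B_1}|\nabla f|^2-\kappa\int_{\de B_1}f^2-2\int_{B_1}h\Delta p\\
&\leq\int_{B_1}\Delta(f^2)\leq C\|h-p\|^2_{L^\infty(B_2)}.
\end{split}
\end{equation}

We measure homogeneity about a point $y$ by means of
\[
S^\kappa_{y,t}h(x)=t^{-\kappa}h(y+t(x-y))-h(x),\qquad\tfrac12\leq t\leq1.
\]

\begin{lem}
\label{lem.rigid}
Let $\kappa,\delta>0$. Let $y_0=0,y_1,\dots,y_{n-2}\in\overline{B_1^*}$ span a simplex of $(n-2)$-volume at least $\delta$, and let $L$ be their linear span. Let $h$ be a model solution in $B_4$ with $\|h\|_{L^\infty(B_4)}=1$ and $|S^\kappa_{y_i,t}h|\leq\zeta$ in $B_4$ for all $i$ and $t$. Then there is a $\kappa$-homogeneous model solution $p$, invariant along $L$ and possibly zero, with
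\[
\|h-p\|_{L^\infty(B_4)}\leq C(n,\kappa,\delta)\,\zeta.
\]
\end{lem}

\begin{proof}
By a rotation we fix $L$. If the lemma fails, there are $h_k$, $\zeta_k$, and closest admissible $p_k$ such that $d_k=\|h_k-p_k\|_{L^\infty(B_4)}\leq1$ satisfies $\zeta_k/d_k\to0$. For every $\kappa$-homogeneous model solution $q$, the hypothesis at $y_0$ and subharmonicity give
\begin{equation}
\label{eq.inout}
\|h_k-q\|_{L^\infty(B_4)}\leq2^\kappa\|h_k-q\|_{L^\infty(B_2)}+\zeta_k\leq C\|h_k-q\|_{L^2(B_3)}+\zeta_k.
\end{equation}
Along a subsequence, $h_k\to p$ locally in $C^1$ on each side. The limit is $\kappa$-homogeneous about $n-1$ affinely independent points of $L$, and hence invariant along $L$. By \eqref{eq.inout}, $p\neq0$ and $d_k\to0$. So $p_k\to p$.

In polar coordinates $p=r^\kappa g(\theta)$, with $g''+\kappa^2g=0$ on $(0,\pi)$. On the thin half-space $\{\theta=0\}$, either $p>0$ or $\de_np<0$ from above. Thus, on compact subsets of it and for large $k$, the functions $h_k$, $p_k$, and $p$ all satisfy the Neumann condition or all satisfy the Dirichlet condition. In particular, $p_k$ is a positive multiple of $p$.

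By Caccioppoli's inequality, a subsequence of $(h_k-p_k)/d_k$ converges weakly in $H^1(B_3)$ and strongly in $L^2(B_3)$. The limit is even, $\kappa$-homogeneous, invariant along $L$, and harmonic in $B_3^+$. It satisfies the same condition as $p$ on $\{\theta=0\}$, so it equals $cp$ for some $c\in\R$. For large $k$ the function $q=p_k+cd_kp$ is admissible, and \eqref{eq.inout} gives $\|h_k-q\|_{L^\infty(B_4)}=o(d_k)$. This contradicts the choice of $p_k$.
\end{proof}

\subsection{Approximation by model solutions}

\begin{lem}
\label{lem.approx}
Let $G(M,x)$ be continuous and uniformly elliptic with universal constants, and assume that $|G(M,x)-\tr M|\leq\eps(1+|M|^2)$ with $\eps\leq1$. Let $w$ solve \eqref{eq.main} with operator $G$ and zero obstacle. There are universal $\alpha,\theta>0$ and $C$ such that:
\begin{enumerate}[(a)]
\item If $|w|\leq1$, then $\|w\|_{C^\alpha(\overline{B_{1/2}})}\leq C$.
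\item If $\|w\|_{C^\alpha(\overline{B_1})}\leq1$, and $h$ is the solution for the Laplacian and the zero obstacle with $h=w$ on $\de B_1$, then $|w-h|\leq C\eps^\theta$ in $B_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We argue as in \cite[Proposition 2.1]{Fer16}. A barrier in each half ball gives $w\geq-C|x_n|$ in $B_{7/8}$. Let $z\in B_{3/4}$ be a contact point and let $r<\frac18$. The weak Harnack inequality for $w+Cr$ in $B_r(z)$, followed by the local maximum principle for the subsolution $w^+$, gives $|w|\leq Cr$ in $B_{r/4}(z)$. Interior H\"older estimates away from the contact set complete the proof.

(b) For $z\in\de B_1$, comparison with $w(z)\pm C(1-x\cdot z)^{\alpha/2}$ gives $|h(x)-w(z)|\leq C|x-z|^{\alpha/2}$. Together with the interior Lipschitz estimate, this bounds $h$ in $C^{\alpha/4}(\overline{B_1})$.

We may assume that $\eps$ is small. Let $\mu=\eps^{1/4}$ and $\sigma=C_1\eps^{1/2}$, and maximise
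\[
w(x)-h(y)-\frac{|x-y|^2}{2\mu}+\sigma|x|^2
\]
over $\overline{B_1}\times\overline{B_1}$. At a maximum point $|x-y|\leq C\mu^{1/2}$. If $x$ or $y$ lies on $\de B_1$, the maximum is at most $C\mu^{\alpha/8}+\sigma$. The same is true if $x$ is a contact point of $w$, since then $w(x)=0\leq h(x)$. In the remaining case, \cite[Theorem 3.2]{CIL92} gives matrices $X\leq Y$ of norm at most $C/\mu$ with
\[
G(X-2\sigma I,x)\geq0\geq\tr Y.
\]
Then $2n\sigma\leq C\eps\mu^{-2}$, which is false for $C_1$ large. This bounds $w-h$ from above. The bound for $h-w$ is obtained by exchanging the two functions.
\end{proof}

\begin{lem}
\label{lem.normal}
Let $z\in E$ and $\kappa=\kappa(z)$. There are $\beta>\kappa$, a polynomial $Q$ with $\deg(x_nQ)\leq\kappa$, and a linear map $A$ preserving the thin space, with $|A|,|A^{-1}|\leq K$ for a universal $K\geq1$, such that
\[
w(x)=(u-\varphi-x_nQ)(z+Ax)
\]
has the following properties. It is $O(|x|^k)$ for every $k<\kappa$ and for no $k>\kappa$. Moreover, for every small $r$ there is a model solution $h$ in $B_r$ with $|w-h|\leq r^\beta$.
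\end{lem}

\begin{proof}
Let $z=0$. Take $k<\kappa$ close to $\kappa$ in the definition of the order, and discard from $x_nQ$ the terms of degree at least $k$. The resulting polynomial does not depend on $k$. So $\psi=\varphi+x_nQ$ satisfies $u-\psi=O(|x|^k)$ for every $k<\kappa$.

The Taylor series of the smooth function $f=F(D^2\psi)$ has no term of degree $l<\kappa-2$. Otherwise take the least such $l$. For each small $r$ there is a ball of radius $cr$ in $B_r\setminus B_r^*$ on which $|f|\geq cr^l$. There
\[
\M^-(D^2(u-\psi))\leq-f\leq\M^+(D^2(u-\psi)).
\]
Comparison with a paraboloid shows that $u-\psi$ oscillates by at least $cr^{l+2}$, a contradiction.

Let $\mathcal L=F_{ij}(D^2\psi(0))\de_{ij}$. The map $q\mapsto\mathcal L(x_n^2q)$ is injective, and hence bijective, on homogeneous polynomials of a given degree. If $\kappa$ is an integer, so that $\kappa\geq3$, we add to $\psi$ a term $x_n^2q$ of degree $\kappa$ that cancels the part of $f$ of degree $\kappa-2$. In all cases we now have $f=O(|x|^{\lfloor\kappa\rfloor-1})$.

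Choose $A$ preserving the thin space with $AA^T=DF(D^2\psi(0))$, and let $w(x)=(u-\psi)(Ax)$. For $2<k<\kappa$ and small $r$, the function $r^{-k}w(r\,\cdot)$ is bounded by $1$. It solves the problem with zero obstacle for
\[
G(M,x)=r^{2-k}F\big(D^2\psi(rAx)+r^{k-2}A^{-T}MA^{-1}\big).
\]
Since $F$ is smooth and globally Lipschitz,
\[
|G(M,x)-\tr M|\leq C\big(r^{\lfloor\kappa\rfloor+1-k}+r|M|+r^{k-2}|M|^2\big)\leq Cr^{\alpha_0}(1+|M|^2),
\]
where $\alpha_0>0$ is independent of $k$ for $k$ close to $\kappa$. Fix $k$ and $\beta$ with $\kappa<\beta<\min\{k+\theta\alpha_0,\lfloor\kappa\rfloor+1\}$. By Lemma~\ref{lem.approx}, in every small ball $B_r$ the even part of $w$ is within $r^\beta$ of a model solution, and the odd part is within $r^\beta$ of an odd harmonic function.

Summing the Taylor expansions of the differences of these harmonic functions over dyadic scales, we find that the odd part of $w$ is an odd polynomial of degree at most $\kappa$, up to $O(|x|^\beta)$. We absorb this polynomial into $x_nQ$ and decrease $\beta$ slightly. The definition of $\kappa$ excludes $w=O(|x|^k)$ with $k>\kappa$.
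\end{proof}

\subsection{A substitute for the frequency}
Let $z\in E$, let $w$ be as in Lemma~\ref{lem.normal}, and set
\[
r_j=2^{-j},\qquad\rho_j=\frac{r_j}{10K^3},\qquad R_j=2K\rho_j,\qquad a_j=a_w(4r_j).
\]
Let $h_j$ be the model solution that approximates $w$ in $B_{8r_j}$.

\begin{lem}
\label{lem.freq}
There are a rational $q\in(0,1)$ and an index $j_0$ such that
\[
e_j=\log_2(a_j/a_{j+1})-\kappa+q^j,\qquad j\geq j_0,
\]
decreases to $0$. Moreover, with $s_j=(e_j-e_{j+1})^{1/2}$ and $\zeta_j=s_j+e_j$, we have for $j\geq j_0$:
\begin{enumerate}[(a)]
\item $|w-h_j|\leq s_j^2a_j$ and $|h_j|\leq Ca_j$ in $B_{r_j}$, and $a_{h_j}(R_j)\geq a_j/C$;
\item $|S^\kappa_{0,t}w|\leq C\zeta_ja_j$ in $B_{r_j}$;
\item $e_j\leq N_{h_j}(R_j)-\kappa+C\zeta_j^2$.
\end{enumerate}
The constant $C$ depends only on $n$, $K$, $q$, and an upper bound for $\kappa$.
\end{lem}

\begin{proof}
Write $D_j=\log_2(a_j/a_{j+1})$ and fix $\kappa<k<k'<\beta$. By subharmonicity, $|w|\leq C(a_j+r_j^\beta)$ in $B_{2r_j}$. Hence $a_j/r_j^k$ is unbounded, and there are arbitrarily large $j$ with $a_{j+1}\geq r_{j+1}^k$ and $D_j\leq k$.

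Suppose that
\begin{equation}
\label{eq.ind}
a_{j+1}\geq r_{j+1}^{k'}\qquad\textrm{and}\qquad D_j\leq k'
\end{equation}
for some large $j$, and write $h=h_j$. By log-convexity,
\[
a_h(4r_j)\geq a_h(2r_j)\geq a_h(r_j)\geq\frac{a_h(2r_j)^2}{a_h(4r_j)}\geq ca_{j+1}.
\]
So $a_h$ and $a_w$ agree at these three radii up to a relative error $O(r_j^{\beta-k'})$. Up to an error of the same size, $D_j$ and $D_{j+1}$ are therefore equal to
\[
D'=\int_{2r_j}^{4r_j}\frac{N_h(r)}{\log2}\,\frac{dr}r\qquad\textrm{and}\qquad D''=\int_{r_j}^{2r_j}\frac{N_h(r)}{\log2}\,\frac{dr}r,
\]
and $0\leq D''\leq N_h(2r_j)\leq D'$. In particular $D_{j+1}\leq D_j+Cr_j^{\beta-k'}$. Starting from a large index with $D_j\leq k$, we find that \eqref{eq.ind} persists for all later indices and that $D_j$ converges. The limit is the order of vanishing of $w$, which is $\kappa$.

Take a rational $q\in(2^{k'-\beta},1)$. The errors above are $o(q^j)$, so for large $j$
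\[
e_j-e_{j+1}\geq D'-D''+\tfrac12(1-q)q^j.
\]
Thus $e_j$ decreases to $0$, and $q^j\leq Cs_j^2$. This gives (a), since $N_h\leq\kappa+1$ on $(0,2r_j]$. It also gives
\begin{equation}
\label{eq.Nclose}
|N_h(2r_j)-\kappa-e_j|\leq Cs_j^2,\qquad N_h(3r_j)-N_h(2r_j)\leq C(D'-D'')\leq Cs_j^2.
\end{equation}
Hence there is $r\in[2r_j,3r_j]$ with $rN_h'(r)\leq Cs_j^2$. By \eqref{eq.almgren}, $a_Z(r)\leq C\zeta_ja_j$. Since $|Z|$ is subharmonic, the same bound holds for $a_Z$ at all smaller radii, and for $|Z|$ in $B_{r_j}$. Integrating along rays gives (b). Finally, \eqref{eq.almgren} now yields $N_h(2r_j)-N_h(R_j)\leq C\zeta_j^2$, and (c) follows from \eqref{eq.Nclose}.
\end{proof}

We fix these objects once and for all at each $z\in E$, and indicate the point when necessary. The polynomial $Q$ and the map $A$ change with $z$. The next lemma shows that different points can still be compared.

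\begin{lem}
\label{lem.two}
Let $z,z'\in E$ have the same $q$. Let $j\geq j_0(z),j_0(z')$, and assume that $|z-z'|\leq2\rho_j$ and that $\zeta=\max\{\zeta_j(z),\zeta_j(z')\}\leq1/C$. Let $h=h_j$ and $A$ be the objects associated with $z$, and let $y=A^{-1}(z'-z)\in\overline{B^*_{R_j}}$. Then, for $|\kappa-\kappa(z')|\leq1$,
\[
|S^\kappa_{y,t}h|\leq C\big(\zeta+|\kappa-\kappa(z')|\big)a_j(z)\quad\textrm{in }B_{4R_j}.
\]
Here $C$ depends only on $n$, $K$, $q$, and an upper bound for the two orders.
\end{lem}

\begin{proof}
All norms are in $L^\infty(B_{4R_j})$. The continuous even functions that are harmonic in the upper half ball form a closed subspace. It contains no nonzero polynomial vanishing on the thin space. Hence, for $g$ in this subspace and for such polynomials $\Pi$ of bounded degree,
\begin{equation}
\label{eq.LA}
\|g\|\leq C\|g-\Pi\|.
\end{equation}
The function $u-\varphi-x_nQ_{z'}$, written in the coordinates associated with $z$, has the form $w-\Pi$ for such a polynomial $\Pi$. By the choice of $\rho_j$, the ball $B_{4R_j}$ corresponds to a subset of $B_{r_j}$ in the coordinates associated with $z'$. So Lemma~\ref{lem.freq}(a) and \eqref{eq.LA} give
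\[
a_j(z)\leq C\|h\|\leq C\|h-\Pi\|\leq Ca_j(z')+C\zeta^2a_j(z).
\]
By symmetry, $a_j(z)$ and $a_j(z')$ are comparable. Dilations commute with linear changes of variables, so Lemma~\ref{lem.freq}(b) at $z'$ gives
\[
\|S^\kappa_{y,t}h-S^\kappa_{y,t}\Pi\|\leq C\big(\zeta+|\kappa-\kappa(z')|\big)a_j(z).
\]
We conclude by applying \eqref{eq.LA} to $S^\kappa_{y,t}h$ and $S^\kappa_{y,t}\Pi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.3}}

\begin{proof}[Proof of Theorem~\ref{thm.3}]
By Lemma~\ref{lem.freq}(a) and (b), a subsequence of $h_j(r_j\,\cdot)/a_j$ converges to a nonzero $\kappa(z)$-homogeneous model solution. By \cite{FSa24}, there is no such solution with homogeneity in $(2,3)$. This proves (a).

Call $z\in E$ \emph{good} if $\kappa(z)\in\mathcal A$ and $e_j(z)$ decays exponentially in $j$. In the first two steps we show that the other points form a set of dimension at most $n-3$. In the third we study the good points.

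\smallskip\noindent{\bf Step 1:} Fix an integer $l\geq1$ and let $\delta=2^{-l}$. For $\kappa>2$ and rational $q$, let $\eps>0$ be a small constant depending on $\kappa$, $q$, $\delta$, and the universal quantities. By the Lindel\"of property, $E$ is a countable union of sets $E'$ of the following kind. The number $q$ is constant on $E'$. For some $j_1$ and all $z\in E'$, we have $j_0(z)\leq j_1$, and $\zeta_j(z)\leq\eps$ for $j\geq j_1$. Finally, for some $\kappa$, either
\begin{enumerate}[(i)]
\item $\kappa\in\mathcal A$ and $\kappa(z)=\kappa$ on $E'$, or
\item $\kappa\notin\mathcal A$ and $|\kappa(z)-\kappa|<\eps$ on $E'$.
\end{enumerate}
In case (i), we call $j\geq j_1$ \emph{fast} for $z$ if $e_j(z)\leq C_*s_j(z)^2$, with $C_*$ to be chosen, and \emph{slow} otherwise. In case (ii) we declare all indices slow.

We claim that, in any ball of radius $\rho_j$, the points of $E'$ for which $j$ is slow lie within $\delta\rho_j$ of an affine plane of dimension $n-3$. If not, there are such points $z_0,\dots,z_{n-2}$ spanning a simplex of volume at least $c(\delta\rho_j)^{n-2}$. Let
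\[
s=\max_is_j(z_i),\qquad e=\max_ie_j(z_i).
\]
By Lemma~\ref{lem.two}, Lemma~\ref{lem.rigid} applies to a multiple of $h_j(R_j\,\cdot)$, where $h_j$ is associated with any one of the $z_i$.

In case (ii) it applies with $\zeta=C\eps$, and necessarily $p=0$. So $1\leq C\eps$, which is false for $\eps$ small.

In case (i) it applies with $\zeta=C(s+e)$. By \eqref{eq.weiss} and Lemma~\ref{lem.freq}(a) and (c), we get $e_j(z_i)\leq C(s+e)^2$ for every $i$. Since $e\leq\eps$ is small, this gives $e\leq C_*s^2$, which fixes $C_*$. Then $j$ is fast for the point at which $s$ is attained. This contradiction proves the claim.

\smallskip\noindent{\bf Step 2:} Consider the indices $j_1+il$, for $0\leq i<J$. Let $E_J$ be the set of points of $E'$ for which at most $J/l$ of them are fast. At a fast index, $e_{j+1}\leq(1-1/C_*)e_j$. So every point of $E'$ that is not good belongs to $E_J$ for infinitely many $J$.

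Split $E_J$ into at most $2^J$ classes, according to which indices are fast, and cover each class scale by scale. At a slow index, Step 1 allows us to replace a ball of radius $\rho_j$ by $C_n\delta^{3-n}$ balls of radius $\rho_{j+l}=\delta\rho_j$. At a fast index, $C_n\delta^{1-n}$ balls suffice. Since $\delta^{-2J/l}=4^J$, the set $E_J$ is covered by $C(8C_n\delta^{3-n})^J$ balls of radius $\rho_{j_1}\delta^J$. Therefore the points of $E$ that are not good form a set of dimension at most
\[
n-3+\frac{\log_2(8C_n)}{l}.
\]
This set does not depend on $l$, and we let $l\to\infty$.

\smallskip\noindent{\bf Step 3:} At a good point, both $\zeta_j$ and $\log_2(a_j/a_{j+1})-\kappa$ decay exponentially. Hence $a_j/r_j^\kappa$ has a finite positive limit. Summing Lemma~\ref{lem.freq}(b) over the scales, we obtain
\[
w=p_z+O(|x|^{\kappa+\alpha})
\]
for some $\alpha>0$ and some nonzero $\kappa$-homogeneous model solution $p_z$. Let $L_z$ be the space of thin directions along which $p_z$ is invariant. Since $\kappa>1$, we have $\dim L_z\leq n-2$.

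Split the good points into countably many sets $E''$ on which $\kappa$, $q$, $j_0$, and $k=\dim L_z$ are constant, and on which $\zeta_j\to0$ uniformly. This is possible because the decay is exponential. Let $z'\to z$ within $E''$, and apply Lemma~\ref{lem.two} with $\rho_{j+1}<|z'-z|\leq\rho_j$. In the limit, $p_z$ is $\kappa$-homogeneous about every accumulation point of $A_z^{-1}(z'-z)/R_j$. Such a point therefore belongs to $L_z$. Thus the tangent cone of $E''$ at each of its points lies in a subspace of dimension $k$. By the cone criterion \cite[Lemma 15.13]{Mat95}, $E''$ is contained in countably many Lipschitz graphs of dimension $k$. This proves (c). Adding the sets with $k\leq n-3$ to the exceptional set proves (b).
\end{proof}

\subsection{Unique continuation}
To rule out points of infinite order, we use a theorem of Armstrong and Silvestre \cite{AS11}. It states that if $F$ is uniformly elliptic, $F(0)=0$, and $F$ is $C^{1,1}$ near $0$, then a solution to $F(D^2u)=0$ in a connected open set that vanishes on a ball is identically zero.

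\begin{prop}
\label{prop.ucp}
Let $F\in C^\infty$ satisfy \eqref{eq.F}, and let $u$ solve \eqref{eq.main} with $\varphi=0$. If $u$ vanishes to infinite order at a point of $B_1^*$, then $u\equiv0$.
\end{prop}

\begin{proof}
By \cite{AS11}, applied in $B_1^\pm$, it is enough to show that $u$ vanishes near the point. Suppose that it does not. After an affine change of variables, the point is $0$ and $|F(M)-\tr M|\leq C|M|^2$. The function
\[
b(t)=-\log\|u\|_{L^2(B_{e^{-t}})}
\]
is finite, continuous, and nondecreasing, and $b(t)/t\to\infty$. There are arbitrarily large $T$ with $b(T+1/b(T))\leq2b(T)$, since otherwise $b$ would blow up in finite time.

Let $\omega(s)=s^2/(1+s)$, so that $0\leq\omega'\leq1$ and $\omega''=2(1+s)^{-3}$ for $s\geq0$. The quotient $b(t)/\omega(t-T)$ attains its minimum $\mu$ over $t>T$ at some $t_0$. Put $b_0=b(t_0)$. For large $T$ we have
\[
1\leq\mu\leq4b_0^3,\qquad\frac1{2b_0}\leq t_0-T\leq b_0.
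\]
Let $\eta=b_0^{-4}$. Since $\mu\,\omega(\cdot-T)$ touches $b$ from below at $t_0$,
\begin{equation}
\label{eq.touch}
b(t_0-3\eta)\geq b_0-1,\qquad b(t_0-\eta)+b(t_0+\eta)-2b_0\geq b_0^{-11}.
\end{equation}

Let $r=e^{-t_0+\eta}$. The function $|u|$ is a subsolution for $\M^+$. By the first inequality in \eqref{eq.touch}, the local maximum principle, and the Lipschitz estimate, the $C^{0,1}(\overline{B_1})$ norm of $u(r\,\cdot)$ is at most
\[
\ell=Cb_0^Cr^{-n/2}e^{-b_0}.
\]
We apply Lemma~\ref{lem.approx}(b) to $u(r\,\cdot)/(2\ell)$, with $\eps=C\ell r^{-2}$. Since $t_0=o(b_0)$ as $T\to\infty$, we obtain a solution $h$ for the Laplacian in $B_r$ with
\[
|u-h|\leq e^{-(1+\theta/2)b_0}.
\]
Now $\|h\|^2_{L^2(B_\rho)}$ is a log-convex function of $\log\rho$, because the even and odd parts of $h$ are orthogonal and both have monotone frequency. Using this at the radii $e^{-t_0}$ and $e^{-t_0\pm\eta}$, together with \eqref{eq.touch}, we find
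\[
1\leq\exp(-b_0^{-11})+Ce^{-\theta b_0/2}.
\]
This is false when $T$, and hence $b_0$, is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.1}]
By \cite{RS17} and Theorem~\ref{thm.1}(a), the regular and the singular points lie in countably many $C^1$ manifolds of dimension at most $n-2$. It remains to consider a flat point, which we take to be the origin.

(a) By Theorem~\ref{thm.3}(c), it suffices to show that its order is finite. Otherwise $u$ has a full Taylor series at $0$ whose terms vanish on the thin space. They are even in $x_n$, and hence divisible by $x_n^2$. Suppose that there is a first nonzero term $\Pi$. If it has degree two, then $\Pi=cx_n^2$ and $F(D^2\Pi)=0$, so $c=0$. If it has higher degree, then blowing up the equation gives $F_{ij}(0)\de_{ij}\Pi=0$, and again $\Pi=0$. So $u$ vanishes to infinite order. By Proposition~\ref{prop.ucp}, $u\equiv0$, and there is no free boundary.

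(b) The inequality $u(x)\leq u(x',0)$ and \eqref{eq.exp} force $P_0(x)-P_0(x',0)=cx_n^2$ with $c\leq0$. At a flat point this gives $D^2P_0\leq D^2\varphi(0)$. Then $0=F(D^2P_0)\leq F(D^2\varphi(0))<0$, which is impossible.
\end{proof}

\end{document}
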